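# Locally conformally Kähler nilmanifolds: a proof of Ugarte's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a nilmanifold carrying a strict locally conformally Kähler (LCK) structure is a quotient of the Heisenberg group times $\mathbb R$. No invariance of the complex structure or of the metric is assumed. The main step is that an enlargeable manifold with an exact LCK metric admits a Vaisman metric. We also prove that every compact strict LCK manifold has Todd genus zero.

## 1. Introduction

Throughout, $M$ is a compact connected complex manifold of dimension $n\ge2$. A Hermitian form $\omega$ is *LCK* if $d\omega=\theta\wedge\omega$ for a closed 1-form $\theta$, the Lee form. It is

- *strict* if $\theta$ is not exact;
- *exact* if $\omega=d\eta-\theta\wedge\eta$ for some real 1-form $\eta$;
- *Vaisman* if $\theta$ is parallel and nonzero.

Vaisman metrics are exact, and exact metrics are strict. A *nilmanifold* is a compact quotient $\Gamma\backslash G$ of a simply connected nilpotent Lie group by a lattice. Let $H_{2n-1}$ be the Heisenberg group of dimension $2n-1$. All nilmanifolds with $G=H_{2n-1}\times\mathbb R$ carry Vaisman structures [CFL]. Ugarte [Ug] conjectured that no other nilmanifold carries a strict LCK structure; see also the formulations in [Ba, CDMY2].

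**Previous results.** The conjecture was known in the following cases.

- The complex structure is left-invariant: Ugarte [Ug] for $n=3$, and Sawai [Sa] for all $n$.
- $n=2$: Bazzoni and Marrero [BM].
- The metric is Vaisman: Bazzoni [Ba], with a second proof in [CDMY2].
- The metric has an LCK potential: Gomes [Go1], who also treats solvmanifolds.

The general case is recorded as open in [Ba, CDMY2, Go1]. As noted in [St], few topological obstructions to strict LCK metrics are known in arbitrary dimension beyond $b_1\neq0$.

**New results.**

**Theorem A.** *Suppose that $M$ has a strict LCK metric and is homotopy equivalent to a nilmanifold $\Gamma\backslash G$. Then $G\cong H_{2n-1}\times\mathbb R$. Moreover, $M$ is a holomorphic principal elliptic bundle over a complex torus, and it is biholomorphic to a nilmanifold with a left-invariant complex structure.*

In particular, no complex structure on a real torus admits a strict LCK metric.

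Call $M$ *enlargeable* if, for a fixed metric and every $\varepsilon>0$, some finite cover of $M$ has a smooth $\varepsilon$-Lipschitz map of nonzero degree to the unit sphere $S^{2n}$. Compact solvmanifolds, and so nilmanifolds, are enlargeable. So is every manifold with a map of nonzero degree to an enlargeable one [GL].

**Theorem B.** *If $M$ is enlargeable and has an exact LCK metric, then $M$, with the same complex structure, has a Vaisman metric.*

**Theorem C.** *If $M$ has a strict LCK metric, then $\chi(M,\mathcal O_M)=0$.*

**Method.** Cappelletti-Montano, De Nicola, Marrero and Yudin [CDMY1] classified Sasakian nilmanifolds by mapping the Chevalley–Eilenberg algebra into Tievsky's finite model and using that the top class survives. We use this idea in §7. A general LCK manifold has no such model, so our main task is to show that the topology forces one to exist.

An index argument produces many holomorphic forms on the universal cover (§§3–4). These define a foliation by curves (§5), which turns out to be generated by the Lee fields of a Vaisman metric (§6). The use of index theory and of a bounded primitive is inspired by [GL] and [Gr].

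## 2. Preliminaries

Let $\omega$ be a strict LCK metric. Let $X\to M$ be the universal cover, with deck group $\Gamma$. We omit pullbacks from the notation. Choose $\rho:X\to\mathbb R$ with $d\rho=-\theta$. Then $\gamma^*\rho=\rho+\ell(\gamma)$ for a nonzero homomorphism $\ell:\Gamma\to\mathbb R$, and $\Omega=e^\rho\omega$ is Kähler. In the exact case, $\Omega=d(e^\rho\eta)$.

For $z\in\mathbb C$ put
$$d_z=d-z\,\theta\wedge{}=e^{-z\rho}\,d\,e^{z\rho}=\partial_z+\bar\partial_z .$$
These operators are defined on $M$, and $d_1\omega=0$.

Strictness and exactness are conformally invariant. By Gauduchon's theorem we may therefore assume $\partial\bar\partial\omega^{n-1}=0$. Stokes' theorem gives
$$\int_M i\partial\bar\partial\rho\wedge\omega^{n-1}=(n-1)\int_M i\partial\rho\wedge\bar\partial\rho\wedge\omega^{n-1}>0. \tag{1}$$

**Lemma 1.** *(i) $M$ is not Moishezon.*

*(ii) Let $F$ be a holomorphic vector bundle on $M$. Then $\bar\partial_z$ is injective on smooth sections of $F$ for all $z$ outside a discrete subset of $\mathbb C$.*

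*Proof.* (i) The form $i\partial\bar\partial\rho=d(i\bar\partial\rho)$ is exact on $M$. By (1) it is not $i\partial\bar\partial$ of a function on $M$. But Moishezon manifolds satisfy the $\partial\bar\partial$-lemma.

(ii) Fix a Hermitian metric on $F$. If $\bar\partial_z\alpha=0$ and $\alpha\ne0$, then $e^{z\rho}\alpha$ is holomorphic. Hence, as currents,
$$i\partial\bar\partial\log|\alpha|^2\ge -C\omega-2(\operatorname{Re}z)\,i\partial\bar\partial\rho ,$$
where $C$ depends only on the curvature of $F$. Integrating against $\omega^{n-1}$ and using (1) bounds $\operatorname{Re}z$ from below. So some $\bar\partial_{z_0}$ is injective. Now apply the analytic Fredholm theorem to the elliptic family $\bar\partial_{z_0}^*\bar\partial_z$, which is invertible at $z_0$. ∎

## 3. An a priori estimate

Fix $a,b\in\mathbb R$ and put
$$z_k=\tfrac a2(k-n+1)+ib,\qquad 0\le k\le n .$$
For $\alpha=\sum_k\alpha_k$, with $\alpha_k$ of type $(k,0)$, define
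$$P_k=\partial_{z_k}\alpha_k,\qquad Q_k=\bar\partial_{z_k}\alpha_k,\qquad D\alpha=\sum_k(P_k+i\Lambda Q_k).$$
Here $\Lambda$ is the adjoint of $\omega\wedge{}$. Let $D^+$ and $D^-$ be the restrictions of $D$ to degrees $k\equiv n$ and $k\not\equiv n \pmod 2$.

The Kähler identities hold at the level of symbols, so $D$ has the principal symbol of $\partial+\partial^*$. Thus $D^\pm$ are elliptic, and
$$\operatorname{ind}D^+=-\operatorname{ind}D^-=(-1)^n\chi(M,\mathcal O_M). \tag{2}$$

**Proposition 2.** *If $a=1$, then on every finite cover of $M$ the $L^2$ norms satisfy*
$$\sum_k\big(\|P_k\|^2+\|Q_k\|^2\big)\le4\|D\alpha\|^2. \tag{3}$$
*If $\omega$ is exact, the same holds for all $a$ in an open interval around $1$ that does not depend on the cover.*

*Proof.* Write $dv=\omega^n/n!$. We use two pointwise identities, the first for $0\le k\le n-1$ and the second for $1\le k\le n-1$:
$$i^{(k+1)^2}d_{z_k}\alpha_k\wedge\overline{d_{z_k}\alpha_k}\wedge\frac{\omega^{n-k-1}}{(n-k-1)!}=\big(|P_k|^2+|\Lambda Q_k|^2-|Q_k|^2\big)dv, \tag{4}$$
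$$i^{k^2}d_{z_{k-1}}\alpha_{k-1}\wedge\overline{d_{z_{k+1}}\alpha_{k+1}}\wedge\frac{\omega^{n-k-1}}{(n-k-1)!}=\langle P_{k-1},\Lambda Q_{k+1}\rangle\,dv. \tag{5}$$

To check them, write $Q_k=Q_k^0+\omega\wedge\beta_k$ with $Q_k^0$ primitive and $\beta_k$ of type $(k-1,0)$. Then
$$\Lambda Q_k=(n-k+1)\beta_k,\qquad |Q_k|^2=|Q_k^0|^2+(n-k+1)|\beta_k|^2 .$$
By the Hodge–Riemann relations, the left side of (4) is
$$\big(|P_k|^2-|Q_k^0|^2+(n-k+1)(n-k)|\beta_k|^2\big)dv,$$
which proves (4). In (5), only $P_{k-1}\wedge\overline{Q_{k+1}}$ has the right type, and $Q^0_{k+1}\wedge\omega^{n-k-1}=0$. What remains is $(n-k)\langle P_{k-1},\beta_{k+1}\rangle dv$, which proves (5). For $k=n$ we have $P_n=0$ and $|\Lambda Q_n|=|Q_n|$, so the right side of (4) is zero.

Put $\omega_1=\omega$, and in the exact case put $\omega_a=d_a\eta$. Then $d_a\omega_a=0$ and $\omega_a-\omega=O(|a-1|)$. The weights satisfy
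$$z_k+\bar z_k+a(n-k-1)=0=z_{k-1}+\bar z_{k+1}+a(n-k-1).$$
Therefore the left sides of (4) and (5) become $d$-exact when $\omega$ is replaced by $\omega_a$.

Let $\mathcal E$ be the left side of (3), and let $\mathcal S=\sum_k(\|P_k\|^2+\|\Lambda Q_k\|^2)$. Integrating (4) and (5) gives
$$\sum_k\|Q_k\|^2=\mathcal S+O(|a-1|)\mathcal E,\qquad \|D\alpha\|^2=\mathcal S+O(|a-1|)\mathcal E .$$
The implied constants come from pointwise bounds, so they do not depend on the cover. Hence $\mathcal E\le2\|D\alpha\|^2+C|a-1|\mathcal E$, and (3) follows. ∎

**Proof of Theorem C.** Take $a=1$. By Lemma 1(ii), we can choose $b$ so that every $\bar\partial_{z_k}$ is injective on $(k,0)$-forms. By (3), both $D^+$ and $D^-$ are injective. Both indices are then at most $0$, and (2) gives $\chi(M,\mathcal O_M)=0$. ∎

## 4. Holomorphic sections on the universal cover

In §§4–6 we assume that $\omega$ is exact and $M$ is enlargeable.

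Let $F$ be a Hermitian holomorphic bundle on $M$. A *family of weight $t\in\mathbb R$* is a finite or countable sequence $s=(s^1,s^2,\dots)$ of holomorphic sections of $F$ over $X$ with two properties:

- $|s|^2=\sum_m|s^m|^2$ is locally bounded;
- for each $\gamma\in\Gamma$ there is a unitary operator $U_\gamma$ on the space of square-summable sequences with $\gamma^*s=e^{t\ell(\gamma)}U_\gamma s$.

Thus $s$ is a holomorphic section with values in a Hilbert space, and $\gamma^*|s|^2=e^{2t\ell(\gamma)}|s|^2$.

**Lemma 3.** *Suppose that $F$ has no nonzero family of weight $t$. Then there is $c>0$ such that $\|\bar\partial_t\alpha\|\ge c\|\alpha\|$ for all smooth sections $\alpha$ of $F$ on all finite covers of $M$.*

*Proof.* Otherwise there are finite covers $\Gamma_j\backslash X$ and eigensections $\alpha_j$ of $\bar\partial_t^*\bar\partial_t$ on them, of norm one, with eigenvalues $\varepsilon_j\to0$. Consider the finite tuple $A_j=(\gamma^*\alpha_j)_{\gamma\in\Gamma_j\backslash\Gamma}$ on $X$. The group $\Gamma$ permutes its entries, and
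$$\int_M|A_j|^2dv=1,\qquad\int_M|\bar\partial_tA_j|^2dv=\varepsilon_j .$$
Interior elliptic estimates, squared and summed over the entries, bound each derivative of $A_j$ independently of $j$. Hence a subsequence of the kernels
$$K_j(x,y)=\sum_{\gamma\in\Gamma_j\backslash\Gamma}\gamma^*\alpha_j(x)\otimes\overline{\gamma^*\alpha_j(y)}$$
converges in $C^\infty_{\rm loc}(X\times X)$. The limit $K$ is positive semidefinite and invariant under the diagonal action of $\Gamma$. It is killed by $\bar\partial_t$ in $x$. It is nonzero because $\int_M\operatorname{tr}K(x,x)\,dv=1$.

By the Moore–Aronszajn theorem, $K'=e^{t\rho(x)+t\rho(y)}K$ is the reproducing kernel of a nonzero separable Hilbert space of holomorphic sections. Since $\gamma^*K'=e^{2t\ell(\gamma)}K'$, the operators $e^{-t\ell(\gamma)}\gamma^*$ act unitarily on this space. An orthonormal basis is then a nonzero family of weight $t$, a contradiction. ∎

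**Proposition 4.** *For some $k$, the bundle $F=\Lambda^{k,0}T^*M$ has nonzero families of uncountably many weights.*

*Proof.* Suppose not. If $k\equiv n\pmod2$, then $k-n+1\neq0$. So we can take $b=0$ and choose $a$ near $1$ such that (3) holds and, for each such $k$, there is no nonzero family of $k$-forms of weight $z_k$. By Lemma 3 and (3), there is $c>0$ with
$$\|D^+\alpha\|\ge c\|\alpha\|$$
on all finite covers. The same bound holds for $\mathbb C^m$-valued forms.

Choose a subbundle $E_0\subset S^{2n}\times\mathbb C^m$ with $\operatorname{ch}_n(E_0)\ne0$. Let $f:\hat M\to S^{2n}$ be an $\varepsilon$-Lipschitz map of nonzero degree from a finite cover. Put $E=f^*E_0$, and let $\Pi$ be the orthogonal projection onto $E$ or onto $E^\perp$.

The commutator $[D^+,\Pi]$ has order zero and norm $O(\varepsilon)$. For small $\varepsilon$, the elliptic operator $\Pi D^+$ is therefore injective on forms with values in the image of $\Pi$. So its index is at most $0$, for both choices of $\Pi$.

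On the other hand, $\chi(\hat M,\mathcal O)=0$ by Theorem C, and $\operatorname{ch}(E)=\operatorname{rk}E+\operatorname{ch}_n(E)$. By the Atiyah–Singer theorem, the two indices are the opposite nonzero numbers $\pm\int_{\hat M}\operatorname{ch}_n(E)$. This is a contradiction. ∎

## 5. A foliation by curves

### Removing base points

The entries of a family generate a coherent subsheaf of $\mathcal O(F)$ on $X$. Sections of a coherent subsheaf are closed under locally uniform limits. Hence this subsheaf is $\Gamma$-invariant, and it descends to $M$.

**Lemma 5.** *Let $(\mathcal F_t)_{t\in A}$ be coherent subsheaves of $\mathcal O_M(F)$, where $A\subset\mathbb R$ is uncountable. Then there are nonempty finite sets $A_-,A_+\subset A$ with $\max A_-<\min A_+$ and*
$$\sum_{t\in A_-}\mathcal F_t=\sum_{t\in A_+}\mathcal F_t .$$

*Proof.* Let $W$ be the projective completion of the total space of $F^*$, and let $\mathfrak z$ be the ideal of the zero section. Since $\mathfrak z/\mathfrak z^2=\mathcal O_M(F)$, the $\mathcal F_t$ correspond to ideals $\mathfrak z^2\subset\mathcal I_t\subset\mathfrak z$, compatibly with sums.

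The Douady space of the compact manifold $W$ is second countable, by Fujiki [Fu]. So it has an irreducible closed analytic subset $B$ containing the point $[\mathcal I_t]$ for uncountably many $t$. Choose $B$ of minimal dimension, and let $A_B$ be the set of these $t$. A proper closed analytic subset of $B$ has countably many irreducible components, all of smaller dimension. It therefore contains $[\mathcal I_t]$ for only countably many $t$.

Let $A'\subset A_B$ be uncountable and put $\mathcal J=\sum_{t\in A'}\mathcal I_t$. Since $W$ is compact, finitely many terms suffice. The set $\{b\in B:\mathcal I_b\subset\mathcal J\}$ is closed analytic. Indeed, let $g(x,b)$ run over local generators of the universal ideal. By Krull's theorem, the inclusion says that $g(\cdot,b)$ vanishes in each finite-dimensional space $\mathcal O_{W,x}/(\mathcal J_x+\mathfrak m_x^j)$, and these conditions are holomorphic in $b$.

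By minimality this set is all of $B$. Thus $\mathcal J=\sum_{b\in B}\mathcal I_b$ does not depend on $A'$. Apply this to two uncountable subsets of $A_B$, one lying to the left of the other. ∎

Apply Lemma 5 to the families $s_t$ given by Proposition 4. Let $\mathcal F$ be the common sum, of generic rank $m\ge1$. Taking wedge products of entries gives families $s_{t_1}\wedge\dots\wedge s_{t_m}$ in $\Lambda^mF$, of weight $t_1+\dots+t_m$. Those with all $t_j\in A_-$ generate the rank one image of $\Lambda^m\mathcal F$, and so do those with all $t_j\in A_+$.

By Hironaka's theorem there is a smooth modification $\mu:M'\to M$ on which the pullbacks generate an invertible sheaf $L$. Put $X'=M'\times_MX$, and regard the entries as sections of $L$ over $X'$. Their square sums stay locally bounded, by the maximum principle, since locally we divide by one fixed nonzero holomorphic function.

We obtain finitely many families $\sigma_j$ of sections of $L$, of weights $\lambda_j/2$, and numbers $\lambda_-<\lambda_+$, such that:

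> The $\sigma_j$ with $\lambda_j\le\lambda_-$ have no common zero, and neither do the $\sigma_j$ with $\lambda_j\ge\lambda_+$.

### A Legendre transform

The next construction is an instance of Kiselman's minimum principle [Ki]. In local frames of $L$ pulled back from $M'$, put
$$\psi(x,r)=\log\sum_je^{-\lambda_jr}|\sigma_j(x)|^2,\qquad (x,r)\in X'\times\mathbb R .$$
This function is real analytic, and $\psi(\gamma x,r+\ell(\gamma))=\psi(x,r)$. The derivative $-\psi_r$ is a weighted mean of the $\lambda_j$, and $\psi_{rr}$ is their variance. So $\psi_{rr}>0$, and for each $x$ the range of $-\psi_r$ contains $(\lambda_-,\lambda_+)$.

For $\tau\in(\lambda_-,\lambda_+)$ define real analytic functions $u_\tau$ and $\varphi_\tau$ by
$$\psi_r(x,u_\tau(x))=-\tau,\qquad \varphi_\tau(x)=\psi(x,u_\tau(x))+\tau u_\tau(x).$$
The function $u_\tau$ does not depend on the frame, and
$$\gamma^*u_\tau=u_\tau+\ell(\gamma),\qquad\gamma^*\varphi_\tau=\varphi_\tau+\tau\ell(\gamma),\qquad \frac{d\varphi_\tau}{d\tau}=u_\tau .$$
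Hence $T_\tau=i\partial\bar\partial\varphi_\tau$ descends to $M'$. It is the curvature form of a Hermitian metric on the tensor product of $L$ with a flat line bundle.

Consider the function $\psi(x,2\operatorname{Re}w)$, for $w\in\mathbb C$. It equals $\log|\Sigma|^2$ for the holomorphic map $\Sigma=(e^{-\lambda_jw}\sigma_j(x))_j$. So its Levi form is semipositive. By Cauchy–Schwarz, a $(1,0)$-vector $(\xi,c)$ is null exactly when there is $\kappa\in\mathbb C$ with
$$\xi\sigma_j=(\kappa+c\lambda_j)\sigma_j\quad\text{for all }j. \tag{6}$$
This condition does not involve $w$. At a point with $2\operatorname{Re}w=u_\tau(x)$, implicit differentiation shows that the Levi form equals
$$\partial\bar\partial\varphi_\tau(\xi,\bar\xi)+\psi_{rr}\,|c-\partial u_\tau(\xi)|^2 .$$
Thus $T_\tau\ge0$, and (6) is solvable exactly when $\xi\in\ker T_\tau$ and $c=\partial u_\tau(\xi)$. In particular, $\ker T_\tau$ does not depend on $\tau$.

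Fix $\tau$, and write $T=T_\tau$ and $u=u_\tau$. Let $q$ be the maximal rank of $T$. Since $i\partial\bar\partial u=dT_\tau/d\tau$, the kernel of $i\partial\bar\partial u$ contains $\ker T$. Hence
$$i\partial\bar\partial u\wedge T^q=0. \tag{7}$$
Also, $u-\rho$ descends to $M'$, so **$u-\rho$ is bounded**.

**Proposition 6.** *We have $q=n-1$ and $du\wedge T^{n-1}\not\equiv0$. Moreover, $T^{n-1}$ restricts to zero on every smooth compact hypersurface of $M'$.*

*Proof.* We use Demailly's criterion [De]. Let $R$ be the curvature form of a Hermitian holomorphic line bundle on a compact connected $n$-fold. If $R^n$ has positive integral over the set where $R$ is nondegenerate with at most one negative eigenvalue, then the manifold is Moishezon.

By Lemma 1(i), $M'$ is not Moishezon. Hence $p=n-q\ge1$.

Suppose that $du\wedge T^q\equiv0$. Then
$$e^{-pu}\,\Omega^p\wedge T^q=d\big(e^{-pu}e^\rho\eta\wedge\Omega^{p-1}\wedge T^q\big).$$
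The form in parentheses descends to $M'$, while the left side has positive integral. This contradicts Stokes' theorem, so $du\wedge T^q\not\equiv0$.

The form $e^{-(p-1)u}\Omega^{p-1}\wedge T^q$ also descends to $M'$. Integrating $i\partial\bar\partial$ of it and using (7) gives
$$(p-1)^2\int_{M'}e^{-(p-1)u}\,i\partial u\wedge\bar\partial u\wedge\Omega^{p-1}\wedge T^q=0 .$$
The integrand is nonnegative. It is positive wherever $\mu$ is a local isomorphism and $du\wedge T^q\neq0$. So $p=1$.

Finally, let $Y_0$ be a smooth compact hypersurface, and suppose that $\int_{Y_0}T^{n-1}>0$. Let $\Theta$ be a curvature form of $\mathcal O(Y_0)$. Since $T^n=0$, we have uniformly
$$\varepsilon^{-1}(T+\varepsilon\Theta)^n=nT^{n-1}\wedge\Theta+O(\varepsilon).$$
At almost every point $T$ has rank $n-1$. At such a point, $T+\varepsilon\Theta$ has at most one negative eigenvalue for all small $\varepsilon$. By dominated convergence, Demailly's integral for $T+\varepsilon\Theta$, divided by $\varepsilon$, tends to $n\int T^{n-1}\wedge\Theta>0$. The criterion then applies to $jT+\Theta$ for a large integer $j$, which is impossible. So $\int_{Y_0}T^{n-1}=0$, and the restriction vanishes because $T\ge0$. ∎

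Let $Z\subset M'$ be the set where $\partial u$ is not injective on $\ker T$. It is the locus where the holomorphic linear system (6), with $c=0$, has a nonzero solution $(\xi,\kappa)$. So $Z$ is analytic, and $Z\ne M'$ by Proposition 6.

Off $Z$, the kernel of $T$ is a line, and (6) with $c=1$ has a unique solution. By Cramer's rule this solution is holomorphic. We obtain a holomorphic vector field $V$ on $M'\setminus Z$ with
$$\iota_VT=0,\qquad Vu=1. \tag{8}$$

Now enlarge $Z$ and blow up further. We may then assume that (8) holds on $M^\circ=M'\setminus Y$, where $Y$ is a simple normal crossing divisor, and that $\mu$ identifies $M^\circ$ with the complement of a proper analytic subset of $M$. The construction of $T$ and $u$ commutes with pullback, so Proposition 6 holds on the new model.

## 6. Proof of Theorem B

We show that $V$ extends to $M$ and that its flow has compact closure. Write $\Delta_R$ for the disc of radius $R$ in $\mathbb C$.

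**Lemma 7.** *For almost every $x\in M^\circ$ there is a holomorphic map $f_x:\Delta_1\to M^\circ$ with $f_x(0)=x$ and $f_x'=V\circ f_x$.*

*Proof.* The form $\nu=i\partial u\wedge\bar\partial u\wedge T^{n-1}$ is real analytic on $M'$ and positive on $M^\circ$. By (8), the local complex flow of $V$ preserves $T$ and $du$, and hence $\nu$.

Let $h=\log\|s_Y\|^2$, where $s_Y$ is the canonical section of $\mathcal O(Y)$, measured in a smooth metric. We claim that
$$\int_{M^\circ}|Vh|^{2+\delta}\,\nu<\infty\quad\text{for some }\delta>0. \tag{9}$$
Take coordinates with $Y=\{y_1\cdots y_m=0\}$, and let $d\lambda$ be Lebesgue measure. Write $i\,dy_j\wedge d\bar y_j\wedge T^{n-1}=g_j\,d\lambda$ for $j\le m$. The function $g_j$ is smooth and nonnegative. It vanishes on $\{y_j=0\}$ by Proposition 6, so $g_j=O(|y_j|^2)$.

Locally $h$ is $\sum_{j\le m}\log|y_j|^2$ plus a smooth function. Cauchy–Schwarz therefore gives
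$$|Vh|^2\nu=i\partial h\wedge\bar\partial h\wedge T^{n-1}\le C\,d\lambda .$$
Writing $\nu=v\,d\lambda$, we get $|Vh|^{2+\delta}\nu\le C'v^{-\delta/2}d\lambda$. A sufficiently small negative power of a nonzero real analytic function is locally integrable. This proves (9).

Let $R(x)\in(0,1]$ be the largest radius at most $1$ for which the solution $f_x:\Delta_{R(x)}\to M^\circ$ exists. For fixed $w$, the map $x\mapsto f_x(w)$ is injective and preserves $\nu$ on the open set $\{R>|w|\}$. By Fubini's theorem,
$$\int_{M^\circ}\int_{\Delta_{R(x)}}|Vh|^{2+\delta}(f_x(w))\,dA(w)\,\nu(x)\le\pi\int_{M^\circ}|Vh|^{2+\delta}\nu<\infty .$$
So for almost every $x$, the gradient of $h\circ f_x$ lies in $L^{2+\delta}(\Delta_{R(x)})$. By Morrey's inequality, $h\circ f_x$ is then bounded. Thus $f_x$ has relatively compact image in $M^\circ$, and the solution extends to a larger disc. This forces $R(x)=1$. ∎

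The next lemma adapts Gromov's observation [Gr] that a bounded primitive of a Kähler form excludes entire curves.

**Lemma 8.** *For each $B>0$ there is $C_B$ with the following property. If $f:\Delta_1\to X$ is holomorphic and $\rho\circ f$ has oscillation at most $B$, then $|f'(0)|_\omega\le C_B$.*

*Proof.* Suppose not. Apply Brody's reparametrization [Br] to the projections of the discs to $M$, and lift the limit to $X$. This gives a nonconstant holomorphic map $g:\mathbb C\to X$. Differences of values of $\rho$ are integrals of $-\theta$, so the oscillation bound passes to the limit. Thus $\rho\circ g$ is bounded, and $e^\rho\eta$ has bounded $\Omega$-norm along $g$.

Put $A(r)=\int_{\Delta_r}g^*\Omega>0$. Stokes' theorem and Cauchy–Schwarz give $A(r)^2\le CrA'(r)$, that is, $(-1/A)'\ge1/(Cr)$. Integrating over $[1,\infty)$ gives a contradiction. ∎

**The field $V$ extends.** Lift the discs of Lemma 7 to $X$. By (8), $u(f_x(w))=u(x)+2\operatorname{Re}w$. Since $u-\rho$ is bounded, the oscillation of $\rho\circ f_x$ is bounded independently of $x$. By Lemma 8, $|V|_\omega$ is bounded on a dense subset of $M^\circ$, hence on $M^\circ$. By Riemann's extension theorem, $V$ extends holomorphically to $M$.

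**Its flow has compact closure.** Let $(\phi_w)_{w\in\mathbb C}$ be the flow of $V$, on $M$ and on $X$. For $x\in X$ lying over $M^\circ$, the set of $w$ with $\phi_w(x)$ over $M^\circ$ is the complement of a discrete set, so it is connected. On this set, $u(\phi_w(x))=u(x)+2\operatorname{Re}w$. By density and continuity,
$$|\rho\circ\phi_w-\rho-2\operatorname{Re}w|\le2\sup|u-\rho|\quad\text{on }X,\text{ for all }w\in\mathbb C. \tag{10}$$

Apply Lemma 8 to $\phi_w\circ f$, where $f$ runs over lifts of linear discs of a fixed small radius in a finite atlas of $M$. By (10), the differentials $d\phi_w$ are bounded uniformly in $w$. By Arzelà–Ascoli, the closure $\mathbb T$ of the flow in the Lie group $\operatorname{Aut}(M)$ is a compact torus.

**The Vaisman metric.** The remaining argument is known [KO, Is], and we include it for completeness. The $\mathbb T$-average of $\theta$ is cohomologous to $\theta$. After a conformal change we may therefore assume that $\theta$ is $\mathbb T$-invariant. This changes $\rho$ by a bounded function. Averaging $\omega$, we may also assume that $\omega$ is $\mathbb T$-invariant.

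By Cartan's formula, $V\rho=-\theta(V)$ is constant. By (10), the constant is $1$. Therefore $\mathcal L_V\Omega=\Omega$.

Let $g$ be the Kähler metric of $\Omega$. As $V$ is holomorphic, the equation $\mathcal L_V\Omega=\Omega$ says that $\xi=V+\bar V$ satisfies $\nabla^g\xi=\mathrm{Id}$. The field $\xi$ has no zeros, since $\xi\rho=2$. So $g$ is locally a cone $dr^2+r^2g_S$, with $r=|\xi|_g$. Since $\gamma^*r^2=e^{\ell(\gamma)}r^2$, the metric
$$r^{-2}g=(d\log r)^2+g_S$$
descends to $M$. Its Lee form $-2\,d\log r$ is parallel and nonzero. This proves Theorem B. ∎

## 7. Proof of Theorem A

Let $M$ be strict LCK and homotopy equivalent to $N=\Gamma\backslash G$. Then $M$ is aspherical and enlargeable.

### Step 1: $M$ has a Vaisman metric

The cohomology of $d_1$ is $H^*(\Gamma,\mathbb R_\chi)$ for a nontrivial real character $\chi$. It is classical that this vanishes for finitely generated nilpotent $\Gamma$, and we recall why.

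Let $C$ be the centre of $\Gamma$. An element $c\in C$ acts on the cohomology both trivially and as the scalar $\chi(c)$. This settles the case $\chi|_C\ne1$. Otherwise the Hochschild–Serre terms $H^p(\Gamma/C,\mathbb R_\chi)\otimes H^q(C,\mathbb R)$ vanish, by induction on the nilpotency class.

So $\omega$ is exact. By Theorem B we may replace it by a Vaisman metric.

We use these standard facts about compact Vaisman manifolds [OV].

- The Lee and anti-Lee fields generate a locally free, isometric, holomorphic action of $\mathbb C$.
- Its orbit foliation is transversely Kähler. The basic cohomology $H_B^*$ vanishes above degree $2n-2$, and the basic Kähler class $e$ satisfies $e^{n-1}\ne0$.
- $H^1(M,\mathbb R)=H_B^1\oplus\mathbb R[\theta]$. Each class in $H_B^1$ is represented by the real part of a unique closed basic holomorphic 1-form.

By [CDMY2], the de Rham algebra of $M$ is quasi-isomorphic to the Tievsky-type model
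$$\mathcal M=H_B^*\otimes\Lambda(x,y),\qquad \deg x=\deg y=1,\qquad dH_B^*=0,\quad dx=0,\quad dy=e .$$

### Step 2: the group $G$

This is the argument of [CDMY1], which was applied to Vaisman manifolds in [Ba, CDMY2]. Let $\mathfrak g$ be the Lie algebra of $G$. The Chevalley–Eilenberg algebra $\Lambda\mathfrak g^*$ is the minimal model of $N$, so there is a quasi-isomorphism
$$\Phi:\Lambda\mathfrak g^*\to\mathcal M .$$
It does not kill the top form. Every nonzero element of an exterior algebra divides the top form, so $\Phi$ is injective.

Since $H_B^{2n-1}=0$, at most $2n-2$ independent elements of $\mathfrak g^*$ map into $H^1_B$. Hence $\mathfrak g^*$ has a basis $\alpha_1,\dots,\alpha_{2n-2},\beta,\zeta$ with
$$\Phi\alpha_j\in H_B^1,\qquad\Phi\beta\in x+H_B^1,\qquad\Phi\zeta\in y+H_B^1 .$$
Injectivity gives $d\alpha_j=d\beta=0$. Since $\Phi(d\zeta)=e$, we also get $(d\zeta)^{n-1}\neq0$ and $(d\zeta)^n=0$.

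So $[\mathfrak g,\mathfrak g]$ is a line, which is central by nilpotency, and the bracket is a skew form of rank $2n-2$. Therefore $G\cong H_{2n-1}\times\mathbb R$. **This proves Ugarte's conjecture.**

### Step 3: the complex structure

We now have $C\cong\mathbb Z^2$, $\Gamma/C\cong\mathbb Z^{2n-2}$ and $b_1(M)=2n-1$.

Let $E$ be the closure of the image of $\mathbb C$ in the isometry group; it is a compact torus. By Conner and Raymond [CR], when a torus acts effectively on a closed aspherical manifold, its fundamental group injects into the centre of $\pi_1$. So $\dim_{\mathbb R}E=2$. Thus $E$ is an elliptic curve, and $\pi_1(E)$ has finite index in $C$.

Basic classes vanish on $\pi_1(E)$, so $H_B^1=\operatorname{Hom}(\Gamma/C,\mathbb R)$ by a dimension count. Integrating the basic holomorphic 1-forms gives an $E$-invariant holomorphic map $a:M\to A$ to a complex torus of dimension $n-1$. On fundamental groups, $a$ induces the quotient $\Gamma\to\Gamma/C$.

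The nilmanifold $N$ is a principal 2-torus bundle over $A$, whose fibre has fundamental group $C$. By homotopy lifting, we may take the equivalence $M\to N$ to be a map over $A$. A generic fibre of $a$ is a finite union of free $E$-orbits. Each of them maps to the fibre of $N$ with the same degree $\pm[C:\pi_1(E)]$. The total degree is $\pm1$, so $\pi_1(E)=C$.

For any orbit $E/E_x$, the group $\pi_1(E/E_x)\cong\mathbb Z^2$ maps into $\ker a_*=C$. Its finite index subgroup $\pi_1(E)$ maps isomorphically onto $C$. This forces $E_x=1$, so $E$ acts freely.

Thus $M/E$ is a compact Kähler manifold. By the homotopy sequence, $M/E\to A$ is a holomorphic homotopy equivalence. The Kähler class of $M/E$ is pulled back from $A$, so this map has no fibre of positive dimension. It is finite of degree one, and hence biholomorphic; compare [DY] in the Sasakian case. So $M$ is a holomorphic principal $E$-bundle over $A$.

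In particular, the first basic Chern class of $M$ vanishes. Gomes [Go2] proved that a compact Vaisman $n$-fold with $b_1=2n-1$ and vanishing first basic Chern class is a quotient of $H_{2n-1}\times\mathbb R$ by a lattice, with a left-invariant complex structure. This gives the last assertion of Theorem A. ∎
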